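\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Stability under one Gaussian field and ultrametricity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random measures on a Hilbert space that are stochastically stable under a single Gaussian field with covariance $\xi(R_{1,2})$. We show that they are exactly the mixtures of measures satisfying the Ghirlanda-Guerra identities for the one function $\xi$, and that these identities alone are equivalent to Panchenko's unified stability property. We then prove that such stability forces ultrametricity if and only if $\xi$ is not a monomial. In particular, two powers of the overlap suffice where earlier theorems needed infinitely many.
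\end{abstract}

\section{Introduction and main results.}

The Hamiltonian of a mixed $p$-spin model is a centered Gaussian process $H_N$ on $\{-1,+1\}^N$ with covariance $N\xi(R_{1,2})$, where $R_{1,2}=N^{-1}\sigma^1\cdot\sigma^2$ is the overlap and
\begin{equation}
\xi(r)=\sum_{p\in\PP}a_pr^p,\qquad a_p>0,\qquad \xi(1)<\infty,
\label{xi}
\end{equation}
for a nonempty set $\PP$ of positive integers. By the Dovbysh-Sudakov representation \cite{PDS}, any limit of the overlaps of distinct replicas from the Gibbs measure is generated by a random probability measure $G$ on the unit ball of $\ell_2$, whose law is unique up to isometry. Throughout the paper $G$ is an arbitrary random probability measure on this ball; it need not be atomic or live on a sphere. We write $(\sigma^l)$ for an i.i.d. sample from $G$, $\la\cdot\ra$ for the average over the sample, $\e$ for the remaining expectation, and
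$$
R=(R_{l,l'})=(\sigma^l\cdot\sigma^{l'}),\qquad K_{l,l'}=\xi(R_{l,l'}).
$$
Let $g$ be a centered Gaussian field, independent of $G$, with covariance $\xi(x\cdot x')$. For $t\in\mathbb{R}$ define the probability measure
\begin{equation}
G_t(dx)\ \propto\ \exp\Bigl(tg(x)-\frac{t^2}{2}\xi(|x|^2)\Bigr)G(dx).
\label{tilt}
\end{equation}
Let $(\rho^l)$ be an i.i.d. sample from $G_t$, $\la\cdot\ra_t$ its average and $R^t=(\rho^l\cdot\rho^{l'})$. We will study three properties, each for one fixed function $\xi$.
\smallskip\\
1. {\it (Ghirlanda-Guerra identities \cite{GG})} There is a constant $c$, necessarily equal to $\e\la K_{1,2}\ra$, such that for all $n\geq1$ and all bounded measurable functions $f$ of $(R_{l,l'})_{l,l'\leq n}$,
\begin{equation}
\e\la f\Delta_n\ra=0,\quad\mbox{ where }\quad \Delta_n=c+\sum_{l=2}^nK_{1,l}-nK_{1,n+1}.
\label{GG}
\end{equation}
2. {\it (Stochastic stability \cite{AC})} We call $G$ {\it $\xi$-stable} if
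\begin{equation}
R^t\stackrel{d}{=}R\quad\mbox{ for at least one } t\neq0.
\label{AC}
\end{equation}
3. {\it (Unified stability \cite{PU})} For given numbers $t$ and $c$,
\begin{equation}
\Bigl(\bigl(g(\rho^l)-t(\xi(|\rho^l|^2)-c)\bigr)_{l\geq1},R^t\Bigr)
\stackrel{d}{=}
\Bigl(\bigl(g(\sigma^l)\bigr)_{l\geq1},R\Bigr).
\label{U}
\end{equation}

These properties are usually imposed for all the monomials $\xi(r)=r^p$ at once. In that setting, Panchenko \cite{PU} proved that the first two together are equivalent to the third, and asked whether the third implies ultrametricity. He answered this in \cite{PUltra}: the identities for all $p$ imply ultrametricity, and so they characterize the Ruelle probability cascades (RPC) \cite{Ruelle}, a term in which we include their limits. By the M\"untz theorem, suitable sets of powers with $\sum1/p=\infty$ are enough, which is the basis of the theory of generic models \cite{Pbook}.

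As for stochastic stability, Arguin and Aizenman \cite{AA} derived ultrametricity from stability for infinitely many powers when the overlap takes finitely many values. Arguin \cite{A} obtained the Ghirlanda-Guerra identities for competing particle systems that are stable and ergodic for an interval of values of $t$. Arguin and Chatterjee \cite{ACh} observed that stability for one field can hold without ultrametricity. They conjectured that stability for $p=1$ and infinitely many other powers implies ultrametricity and, moreover, that the measure is then a mixture of RPC. Recently, Aronow and Lopatto \cite{AL} identified the limiting overlap array of the mixed even $p$-spin Ising models, generic or not. Their proof uses the Parisi formula and the spin structure of these models.

Our first result strengthens the theorem of \cite{PU}. Either one of its two hypotheses suffices, and one can work with a single $\xi$, for which no description by the RPC is available.

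\begin{theorem}\label{Th1}
Let $\xi$ be any function of the form (\ref{xi}).

(a) The identities (\ref{GG}) imply (\ref{U}) for all $t$. Conversely, (\ref{U}) for one $t\neq0$ implies (\ref{GG}).

(b) $G$ is $\xi$-stable if and only if its law is a mixture of laws satisfying (\ref{GG}). In this case (\ref{U}) holds for all $t$ with a random variable $c=c(G)$, and $\xi(R_{1,2})\geq0$ almost surely.
\end{theorem}
It follows that extremal $\xi$-stable laws satisfy (\ref{GG}), as predicted in Conjecture 2 of \cite{ACh}. (The converse is false: mix two RPC with the same $c$.) The last assertion is a version of Talagrand's positivity principle \cite{SG} that needs only one field. Our main result determines exactly when one field forces ultrametricity.

\begin{theorem}\label{Th2}
(a) Suppose that $\PP$ has at least two elements, and let $d$ be their greatest common divisor. If $G$ is $\xi$-stable, in particular if it satisfies (\ref{GG}), then almost surely
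\begin{equation}
R_{1,2}^d\geq\min\bigl(R_{1,3}^d,R_{2,3}^d\bigr)\geq0.
\label{ultra}
\end{equation}

(b) For every $p\geq1$ there is an atomic random measure on the unit sphere, with nonnegative overlaps, which satisfies (\ref{U}) for $\xi(r)=r^p$ and all $t$, but is not ultrametric.
\end{theorem}
The identities for two powers add up, and the changes of density for two powers compose. Therefore, the Ghirlanda-Guerra identities, or stochastic stability, for {\it any two distinct powers} imply (\ref{ultra}). This proves the ultrametricity conjecture of \cite{ACh} with two powers in place of infinitely many. The second half of that conjecture is false in general, for example for $\PP=\{1,2,4,8,\ldots\}$, and the precise answer is as follows.

\begin{theorem}\label{Th3}
Let $\PP$ contain an odd number. The laws that are $r^p$-stable for every $p\in\PP$ coincide with the mixtures of RPC if and only if $\sum_{p\in\PP}1/p=\infty$.
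\end{theorem}

Theorem \ref{Th2} applies to Gibbs measures with no perturbation. Let $H_N$ have covariance $N\xi(R_{1,2})$ on a subset of the sphere of radius $\sqrt N$. Let $\mu_N$ be a probability measure on this subset, possibly random but independent of $H_N$, and let $F_N(\beta)=N^{-1}\e\log\int e^{\beta H_N}d\mu_N$.

\begin{corollary}\label{Cor}
Suppose that $\xi$ is not a monomial and that $F_N$ converges near $\beta>0$ to a function differentiable at $\beta$. Then (\ref{ultra}) holds for every limiting law of the overlaps under the Gibbs measures proportional to $e^{\beta H_N}\mu_N$. In particular, it holds in every Ising mixed $p$-spin model with at least two terms and $\sum2^pa_p<\infty$, at every temperature and external field.
\end{corollary}
Odd interactions are allowed here. On the other hand, the corollary does not cover pure models and does not identify the law of the overlap; for even Ising models, \cite{AL} does both.

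Our starting point is the past velocity of a particle, used in \cite{AA} and \cite{A}. We replace it by a vector attached to each finite set of replicas. The key fact is that this vector does not depend on the order in which replicas are added. When $\xi$ contains two powers, this forces an orthogonality relation, from which ultrametricity follows by elementary geometry. The proof of Theorem \ref{Th2} does not use \cite{PUltra}.

\section{Past velocities.}\label{Sec2}

In this section $G$ is $\xi$-stable. Rescaling $\xi$, we assume that (\ref{AC}) holds for $t=1$. For a closed subspace $V\subseteq\ell_2$ let $\K(V)=\bigoplus_{p\in\PP}V^{\otimes p}$, and let $k(x)=(\sqrt{a_p}\,x^{\otimes p})_{p\in\PP}$, so that $k(x)\cdot k(x')=\xi(x\cdot x')$. Let $B_s$ be an independent cylindrical Brownian motion on $\K(\ell_2)$ and
$$
G^s(dx)=Z_s^{-1}\exp\Bigl(B_s(k(x))-\frac s2|k(x)|^2\Bigr)G(dx),
$$
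where $Z_s$ is the normalization. This is a Markov process of mutually equivalent measures.

A {\it history} is a sequence $\omega=(\nu_j)_{j\leq0}$ of equivalent probability measures on the ball. We write $G=\nu_0$, and $H$ for the closed span of the support of $G$. For an integer $T\geq1$, let $\omega^T$ be the history obtained by appending $G^1,\ldots,G^T$ and shifting the indices. Up to isometry, our $G$ is the last term of a random history which is {\it stationary}, meaning that $\omega^1$ and $\omega$ have the same law up to isometry. Indeed, take an infinite sample from each of $G,G^1,\ldots,G^T$ and label the samples by $-T,\ldots,0$. By (\ref{AC}), the laws of their joint Gram arrays are consistent in $T$. Extend them by Kolmogorov's theorem, and recover the measures by the Gram-Schmidt procedure and the law of large numbers.

Let $A$ be a finite set of indices and $\sigma_A=(\sigma^l)_{l\in A}$. A {\it field over $A$} is a Borel function of $(\omega,\sigma_A)$ that commutes with linear isometries of $H$ into $\ell_2$. Its values may be numbers, or vectors, operators or closed subspaces of $H$ or $\K(H)$. A field $F$ is {\it static} if
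$$
F(\omega^1,\sigma_A)=F(\omega,\sigma_A)\quad\mbox{ almost surely.}
$$
It does not matter here whether $\sigma_A$ is sampled from $G$ or $G^1$, and by stationarity the same equality holds for all $\omega^T$. The letters $x,x'$ will denote further replicas, and $A+x$ stands for $A$ with $x$ added. A {\it static set over $A$} is a set $Q$ of points $x$ whose indicator is a static field over $A+x$.

Statements about replicas are understood almost surely. Spans and convex hulls are closed and essential: the span of $F(x)$, $x\in Q$, means the closed span of the support of the image of $G|_Q$ under $F$. These objects are measurable, since they can be computed from an infinite sample. They depend on $G$ only through its null sets, so they are static when $F$ and $Q$ are.

Let $\p_T$ be the joint law of $\omega$, $B$ and replicas sampled from $G^T$, with expectation $\e_T$, and let
$$
u_A=u_A(G,\sigma_A)=\sum_{l\in A}\Bigl(k(\sigma^l)-\int k\,dG\Bigr).
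$$

\begin{lemma}\label{Lvel}
There are bounded static fields $\ell_A\in\K(H)$ over $A$, with $\ell_\emptyset=0$, which are symmetric in the replicas, consist of symmetric tensors, and have the following properties.

(i) If $h\in\K(H)$ is a bounded static field over $A$, then $\e\la(u_A-\ell_A)\cdot h\ra=0$, and $\e_T(B_T(h)/T-\ell_A\cdot h)^2\to0$ as $T\to\infty$.

(ii) If $A\subseteq A'$ and $\Gamma$ is a static Hilbert-Schmidt operator on $\K(H)$ over $A$, then $\Gamma\ell_{A'}=\Gamma\ell_A$. In particular, $\ell_{A'}\cdot h=\ell_A\cdot h$ for every static vector $h$ over $A$.
\end{lemma}
\pf Under $\p_T$ and given $(\omega,\sigma_A)$, the law of $B_T$ has a density proportional to
$$
\exp\Bigl(\sum_{l\in A}B_T(k(\sigma^l))-|A|\log Z_T\Bigr)
$$
with respect to its Gaussian law. Let $\ell_A^T=\ell_A^T(G,\sigma_A)$ be the conditional mean of $u_A(G^T,\sigma_A)$. By Gaussian integration by parts, the conditional mean of $B_T(h)$ is $T\ell_A^T\cdot h$. The density is log-concave, so by the Brascamp-Lieb inequality \cite{BL} the conditional variance of $B_T(h)$ is at most its Gaussian value $T|h|^2$. (In infinite dimensions, first truncate $k$ to finitely many coordinates.) Thus, for every bounded Borel $h=h(\omega,\sigma_A)$, whether or not it commutes with isometries,
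\begin{equation}
\e_T\bigl(B_T(h)/T-\ell_A^T\cdot h\bigr)^2\leq T^{-1}\e_T|h|^2.
\label{BL}
\end{equation}
By stationarity, $\ell_A^T(\nu_{-T},\sigma_A)$ is the orthogonal projection of $u_A$ onto the space of square integrable fields that depend only on $(\nu_j)_{j\leq-T}$ and $\sigma_A$. These spaces decrease, so the projections converge to a field $\ell_A$. Equivalently,
\begin{equation}
\e_T\bigl|\ell_A(\omega^T,\sigma_A)-\ell_A^T(G,\sigma_A)\bigr|^2\to0.
\label{conv}
\end{equation}

Let us check that $\ell_A$ is static. With $|A|$ replicas, the density of $\p_{T+1}$ relative to $\p_T$ is positive and its law does not depend on $T$, so the two sequences of measures are mutually contiguous. Apply (\ref{BL}) at times $T$ and $T+1$ to $h=\ell_A^{T+1}-\ell_A^T$. Since $B_{T+1}(h)/(T+1)-B_T(h)/T\to0$ in probability, we get $|h|^2\to0$ in probability. By (\ref{conv}), $|\ell_A(\omega^{T+1},\sigma_A)-\ell_A(\omega^T,\sigma_A)|\to0$ in $\p_T$-probability. The law of this variable does not depend on $T$, so it is zero.

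Bounded static fields belong to all the spaces above, which gives the first part of (i). The second part follows from (\ref{BL}) and (\ref{conv}). In (ii) we can assume that $\|\Gamma\|_{HS}\leq1$. Apply (\ref{BL}) for $A$ and $A'$ to $h=\Gamma^*e_i$, where $(e_i)$ is a fixed orthonormal basis of $\K(\ell_2)$, and sum over $i$. We get $\e_T|\Gamma(\ell^T_{A'}-\ell^T_A)|^2\leq4/T$, and (\ref{conv}) finishes the proof.
\qed

We write $\ell_1,\ell_x$ for the velocities of single replicas and set $\delta_{x|A}=\ell_{A+x}-\ell_A$. The symmetry in the replicas gives
\begin{equation}
\delta_{x|A}-\delta_{x|A+x'}=\delta_{x'|A}-\delta_{x'|A+x}.
\label{order}
\end{equation}
To compute these increments, we keep $\sigma_A$ fixed and sample $x$ much later. Let $Q$ be a static set over $A$. On the event $D=\{G(Q)>0\}$ put $\mu_s=G^s(\,\cdot\,|\,Q)$. For a bounded function $F(\omega,\sigma_A,x,x')$ define
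$$
M_S^Q[F]=\frac1S\int_0^S\e\Bigl\la I_D\iint F\,\mu_s(dx)\mu_s(dx')\Bigr\ra\,ds,
$$
where $\sigma_A$ is sampled from $G$, independently of $B$.

\begin{lemma}\label{Lkey}
For every bounded static field $h(x)\in\K(H)$ over $A+x$,
$$
\lim_{S\to\infty}M_S^Q\bigl[\delta_{x|A}\cdot h(x)-(k(x)-k(x'))\cdot h(x)\bigr]=0.
$$
\end{lemma}
\pf Let $h_s(\omega,\sigma_A)=I_D\,\e_B\int h\,d\mu_s$, where $\e_B$ is the expectation in $B$. We first show that, for fixed $s$,
\begin{equation}
\e\Bigl\la I_D\int\ell_{A+x}\cdot h\,d\mu_s\Bigr\ra
=\e\la u_A\cdot h_s\ra+\e\Bigl\la I_D\iint(k(x)-k(x'))\cdot h(x)\,d\mu_s^{\otimes2}\Bigr\ra.
\label{ibp}
\end{equation}
By stationarity, we can compute both sides for $\omega^T$ instead of $\omega$. Then $\sigma_A$ is sampled from $G^T$ and $x$ from $G^{T+s}(\,\cdot\,|\,Q)$. Since $Q$ and $h$ are static, they do not depend on $B$. Gaussian integration by parts in $B_T$ shows that the mean of $I_DB_T(h)/T$ equals the right hand side of (\ref{ibp}). Integrating by parts twice shows that its second moment is bounded in $T$. On $D$, the present law of the replicas has a density relative to $\p_T$ whose distribution does not depend on $T$. So, by Lemma \ref{Lvel}(i), $I_D(B_T(h)/T-\ell_{A+x}\cdot h)\to0$ in probability, and (\ref{ibp}) follows.

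The quantity in the lemma is therefore $\e\la(u_A-\ell_A)\cdot\bar h_S\ra$, where $\bar h_S=S^{-1}\int_0^Sh_s\,ds$. By Lemma \ref{Lvel}(i), it is enough to show that every weak limit point of $\bar h_S$ in $L^2$ is static. Given $(\omega,\sigma_A)$, the vector $Y=I_D\int h\,d\mu_{s+1}$ is a bounded function of $B_{s+1}$. Its mean is $h_{s+1}(\omega,\sigma_A)$, and its conditional mean given $B_1$ is $h_s(\omega^1,\sigma_A)$. The conditional means of $Y-\e_BY$ given the separate unit increments of $B$ are orthogonal projections of equal norm, and they are mutually orthogonal. Hence
$$
\e_B\bigl|h_s(\omega^1,\sigma_A)-h_{s+1}(\omega,\sigma_A)\bigr|^2\leq s^{-1}\sup|h|^2,
$$
and so $\bar h_S(\omega^1,\sigma_A)-\bar h_S(\omega,\sigma_A)\to0$ in $L^2$. By Mazur's lemma, a weak limit point is an almost sure limit of convex combinations of the $\bar h_S$ with $S\to\infty$. By stationarity and the equivalence of $G$ and $G^1$, this convergence also holds almost surely at $(\omega^1,\sigma_A)$. So the limit is static.
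\qed

\section{Proof of Theorem \ref{Th1}.}

We begin with part (a), which does not use Section \ref{Sec2}. The next lemma is in the spirit of the invariance properties in \cite{PUltra}.

\begin{lemma}\label{Linh}
Suppose that (\ref{GG}) holds. Let $G'$ be defined as in (\ref{tilt}) from a field $g'$ whose covariance is any function of the form (\ref{xi}), not necessarily $\xi$. Then (\ref{GG}) holds for $G'$ with the same $\xi$ and $c$, and $f$ may also depend on the values of $g'$ at the first $n$ replicas.
\end{lemma}
\pf Averaging in $g'$ first, we see that (\ref{GG}) for $G$ extends to such functions $f$. Let $w(x)$ be the unnormalized density of $G'$, truncated to lie in $[1/M,M]$. Put $Z=\la w\ra$ and $\tilde f=f\prod_{l\leq n}w(\sigma^l)$. The identity (\ref{GG}) on $n+j$ replicas, applied to $\tilde f\prod_{i\leq j}w(\sigma^{n+i})$, reads
$$
\e\Bigl[\psi(Z)\la\tilde f\Delta_n\ra+\psi'(Z)\bigl\la\tilde fK_{1,n+1}(w(\sigma^{n+1})-Z)\bigr\ra\Bigr]=0
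$$
for $\psi(z)=z^j$. By polynomial approximation, it holds for all $\psi\in C^1[1/M,M]$. For $\psi(z)=z^{-n}$ it becomes (\ref{GG}) for the measure $wG/Z$. It remains to let $M\to\infty$.
\qed

\noindent\textbf{Proof of Theorem \ref{Th1}(a).} Inside $\la\cdot\ra_t$, all overlaps refer to $(\rho^l)$. Let $X_l=g(\rho^l)-t(K_{l,l}-c)$ and $\Psi=f\exp(i\sum_{l\leq n}\lambda_lX_l)$, where $f$ is a bounded function of the overlaps of $n$ replicas. Gaussian integration by parts gives
\begin{equation}
\e\la X_1\Psi\ra_t=i\sum_{l\leq n}\lambda_l\,\e\la K_{1,l}\Psi\ra_t+t\,\e\la\Psi\Delta_n\ra_t.
\label{stein}
\end{equation}
If (\ref{U}) holds for some $t\neq0$, then (\ref{stein}) with $\lambda=0$ is (\ref{GG}).

Conversely, assume (\ref{GG}). By Lemma \ref{Linh}, the last term in (\ref{stein}) vanishes, and by symmetry any $X_j$ can play the role of $X_1$. So the conditional characteristic function $\chi$ of $(X_l)_{l\leq n}$ given the overlaps satisfies $\nabla\chi(\lambda)=-K\lambda\,\chi(\lambda)$. This means that $(X_l)$ is conditionally centered Gaussian with covariance $K$. Finally,
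$$
\frac{d}{dt}\e\la f\ra_t=2t\,\e\Bigl\la f\Bigl(J-n\sum_{l\leq n}K_{l,n+1}+\frac{n(n+1)}2K_{n+1,n+2}\Bigr)\Bigr\ra_t,
\qquad J=\sum_{l<l'\leq n}K_{l,l'}.
$$
By Lemma \ref{Linh}, in this expectation we can replace $n\sum_lK_{l,n+1}$ by $nc+2J$, and $(n+1)K_{n+1,n+2}$ by $c+\sum_lK_{l,n+1}$ and hence by $2c+2J/n$. The derivative is zero, so $R^t\stackrel d=R$ and (\ref{U}) follows.
\qed

We return to the setting of Section \ref{Sec2}. The first assertion below extends Arguin's observation \cite{A} that all particles have the same velocity.

\begin{lemma}\label{Lspeed}
There is a static variable $c(G)$ such that $\ell_x\cdot k(x)=|k(x)|^2-c(G)$. Moreover, $\ell_1\cdot k(x)\geq0$.
\end{lemma}
\pf Let $S\to\infty$ along the integers. For a static set $Q$ over $A$ define, on $D$,
$$
m_S(Q)=\frac1S\int_0^S\e_B\iint k(x)\cdot k(x')\,d\mu_s^{\otimes2}\,ds,
$$
and write $m_S=m_S(G)$ when $Q$ is the whole ball. Since $m_S=S^{-1}\sum_{j<S}\e_Bm_1(G^j)$, the mean ergodic theorem shows that $m_S$ converges in $L^2$ to some $c(G)$ with $\e_Bc(G^1)=c(G)$. As $c(G^1)$ and $c(G)$ have the same law, $c(G)$ is static.

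Put $\gamma(x)=|k(x)|^2-\ell_x\cdot k(x)-c(G)$. We have $\ell_{A+x}\cdot k(x)=\ell_x\cdot k(x)$ by Lemma \ref{Lvel}(ii), so Lemma \ref{Lkey} with $h=k$ gives
\begin{equation}
M_S^Q\bigl[\gamma(x)+\ell_A\cdot k(x)\bigr]=\e\bigl\la I_D(m_S(Q)-m_S)\bigr\ra+o(1).
\label{speed}
\end{equation}
On the other hand, differentiating $\e_B\log G^s(Q)$ in $s$ gives
$$
m_S(Q)-m_S=\frac2S\bigl(\log G(Q)-\e_B\log G^S(Q)\bigr).
$$
This is bounded, and $G^S(Q)\leq1$, so the lower limit of (\ref{speed}) is nonnegative.

When $A=\emptyset$, the limit of (\ref{speed}) is zero. Indeed, in this case $G^S(Q)$ has the same law as $G(Q)$, so $S^{-1}\log G^S(Q)\to0$ in probability on $D$, while its variance in $B$ is $O(1/S)$ by the Gaussian Poincar\'e inequality. Taking $Q=\{\gamma>\eps\}$ and $Q=\{\gamma<-\eps\}$, we conclude that $\gamma=0$. Then taking $A=\{1\}$ and $Q=\{x:\ell_1\cdot k(x)<-\eps\}$ proves the second assertion.
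\qed

\begin{lemma}\label{Lcone}
We have $K_{1,2}\geq0$. Moreover, almost surely, if $\varphi\in\K(H)$ is orthogonal to $\ell_x$ for $G$-almost all $x$, then $\varphi\cdot k(x)$ is constant on the support of $G$.
\end{lemma}
\pf Let $\mathcal C$ be the closed convex cone generated by the vectors $\ell_x$. It is static over $\emptyset$. Write $k(x)=k^+(x)+k^-(x)$, where the two terms are the projections onto $\mathcal C$ and onto its polar cone; they are orthogonal. By Lemma \ref{Lvel}(i), symmetry, and the standard inequality for the projection onto a convex set,
\begin{align*}
0\geq2\,\e\la\ell_1\cdot k^-(\sigma^1)\ra
&=\e\bigl\la(k(\sigma^1)-k(\sigma^2))\cdot(k^-(\sigma^1)-k^-(\sigma^2))\bigr\ra\\
&\geq\e\bigl\la|k^-(\sigma^1)-k^-(\sigma^2)|^2\bigr\ra.
\end{align*}
So $k^-(x)=v$ does not depend on $x$, and $k(x)\in v+\mathcal C$. This gives the second assertion. By Lemma \ref{Lspeed}, $k(\sigma^1)$ has a nonnegative scalar product with all of $\mathcal C$, so $K_{1,2}\geq k(\sigma^1)\cdot v=|v|^2$.
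\qed

\noindent\textbf{Proof of Theorem \ref{Th1}(b).} Let $G$ be $\xi$-stable and let $\theta$ be a bounded static variable over $\emptyset$. Apply Lemma \ref{Lvel}(i) with $A=\{1,\ldots,n\}$ and $h=\theta fk(\sigma^1)$. Since $\ell_A\cdot k(\sigma^1)=K_{1,1}-c(G)$, we get
\begin{equation}
\e\Bigl\la\theta f\Bigl(c(G)+\sum_{l=2}^nK_{1,l}-nK_{1,n+1}\Bigr)\Bigr\ra=0.
\label{GGc}
\end{equation}
Letting $\theta$ be a function of $c(G)$, and letting $f$ run over a countable determining family, we see that almost every conditional law of $G$ given $c(G)$ satisfies (\ref{GG}). Part (a) then gives (\ref{U}), and it also gives the converse statement. Positivity is in Lemma \ref{Lcone}.
\qed

\section{Proof of Theorem \ref{Th2}.}

For part (a), we replace $G$ by its image under $x\mapsto x^{\otimes d}$ and $\PP$ by $\PP/d$, and so assume that $d=1$. Fix an odd $q\in\PP$. Because of this power, $k$ is injective and has a norm continuous inverse. It is also weakly continuous on the ball. Let $\Sigma$ be the weak closure of the support of $G$. For a closed subspace $V\subseteq H$, let $P_V$ and $\Theta_V$ be the orthogonal projections onto $V$ and $\K(V)$, so that $\Theta_Vk(x)=k(P_Vx)$.

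\begin{lemma}\label{Lrep}
Let $Q$ be a static set and $0\leq\Theta\leq1$ a static operator on $\K(H)$, both over $A$. Suppose that $\delta_{x|A}\cdot\Theta k(x)=0$ for $x\in Q$. Then for almost every $x\in Q$ there is a probability measure $\kappa$ on $\Sigma$ such that
\begin{equation}
\delta_{x|A}=k(x)-\int k(z)\,\kappa(dz)
\label{rep}
\end{equation}
and, for every $\eps>0$, $\kappa$ is carried by the weak closure of the support of the restriction of $G$ to
$$
Q_\eps(x)=\bigl\{x'\in Q:|\Theta^{1/2}(k(x')-k(x))|<\eps\bigr\}.
$$
In particular, $\Theta k(z)=\Theta k(x)$ for $\kappa$-almost all $z$.
\end{lemma}
\pf For any static $Q'\subseteq Q$, Lemma \ref{Lkey} with $h=\Theta k$ and the symmetry between $x$ and $x'$ give
\begin{equation}
M_S^{Q'}\bigl[|\Theta^{1/2}(k(x)-k(x'))|^2\bigr]\to0.
\label{slow}
\end{equation}
Fix $\eps,\alpha>0$. For almost all $x\in Q$ the set $Q_\eps(x)$ has positive mass. Let $C(x)$ be the convex hull of $k$ over this set, and let $Q'$ be the set of $x\in Q$ for which $k(x)-\delta_{x|A}$ is at distance more than $\alpha$ from $C(x)$. For $x\in Q'$ let $h(x)$ be the unit vector that points to $k(x)-\delta_{x|A}$ from the nearest point of $C(x)$. Both $Q'$ and $h$ are static, and
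$$
(k(x)-k(x'))\cdot h(x)-\delta_{x|A}\cdot h(x)\geq\alpha\quad\mbox{ for } x'\in Q_\eps(x).
$$
By (\ref{slow}) and Lemma \ref{Lkey}, $G(Q')=0$ almost surely. Thus $k(x)-\delta_{x|A}\in C(x)$. Since the ball is weakly compact, (\ref{rep}) holds for some measure on the weak closure of the support of $G|_{Q_\eps(x)}$. A limit point of these measures as $\eps\downarrow0$ has all the required properties.
\qed

Call a static subspace $V\subseteq H$ over $A$ {\it frozen on $Q$} if $\delta_{x|A}\perp\K(V)$ for $x\in Q$, and simply {\it frozen} if $Q$ is the whole ball. If (\ref{rep}) holds with $P_Vz=P_Vx$ for $\kappa$-almost all $z$, then $\delta_{x|A}\perp\K(V)$. So Lemma \ref{Lrep} has two consequences. First, $V$ is frozen as soon as $\delta_{x|A}\cdot\Theta_Vk(x)=0$. Second, the span of countably many frozen subspaces $V_j$ is frozen, as we see by taking $\Theta=\sum_j2^{-j}\Theta_{V_j}$.

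It follows that some frozen subspace $V$ maximizes $\e\la|P_Vx|^2\ra$. Since the support of $G$ spans $H$, it contains every other frozen subspace almost surely. We denote this largest frozen subspace over $A$ by $H_A$. For single replicas we write $H_l$ or $H_x$, and $P_l$ for the projection onto $H_l$.

\begin{lemma}\label{LH}
(i) If $A\subseteq A'$, then $H_A\subseteq H_{A'}$ and $\ell_{A'}-\ell_A\perp\K(H_A)$.

(ii) $H_A$ contains the range of every static Hilbert-Schmidt operator on $H$ over $A$. In particular, it contains all static vectors over $A$, and $\ell_A\in\K(H_A)$.
\end{lemma}
\pf (i) Take the scalar product of (\ref{order}) with $\Theta_{H_A}k(x)$. The terms $\delta_{x|A}$ and $\delta_{x'|A}$ give zero because $H_A$ is frozen, and $\delta_{x'|A+x}$ gives zero by Lemma \ref{Lvel}(ii). Hence $\delta_{x|A+x'}\cdot\Theta_{H_A}k(x)=0$, and $H_A$ is frozen over $A+x'$. Both claims follow by induction.

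(ii) Normalize the operator $\Gamma$ so that $\|\Gamma\|_{HS}\leq1/2$, and apply Lemma \ref{Lvel}(ii) to $\bigoplus_p(\Gamma^*)^{\otimes p}$. This shows that the closure of the range of $\Gamma$ is frozen. For the last claim, view the $p$th component of $\ell_A$ as an operator $L:H^{\otimes(p-1)}\to H$ and take $\Gamma=LL^*$. The range of $L$ lies in $H_A$ and the tensor is symmetric, so it belongs to $H_A^{\otimes p}$.
\qed

The next lemma is the main step, and the first place where we use two powers.

\begin{lemma}\label{Lorth}
Almost surely, $P_1\sigma^2\in\Sigma\cup\{0\}$, and
\begin{equation}
P_1\sigma^2\neq P_1\sigma^3\quad\Longrightarrow\quad P_2\sigma^3=P_2P_1\sigma^3.
\label{orth}
\end{equation}
\end{lemma}
\pf Let $y(x)=P_1x$, $Q_0=\{y=0\}$ and $Q_+=\{y\neq0\}$. Write $x\sim x'$ if $y(x)=y(x')$, or if $\xi$ is an odd function and $y(x)=-y(x')$. All sets $A$ below contain $1$.

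{\it Step 1. The order of two replicas.} Take $\kappa$ from Lemma \ref{Lrep} with $\Theta=\Theta_{H_A}$, and put $\eta_{x|A}=x-\int z\,\kappa(dz)$. Then $\eta_{x|A}\perp H_A$ and, for $h\in H_1$, $v\in H$ and $p\in\PP$,
\begin{equation}
\delta_{x|A}\cdot(h^{\otimes(p-1)}\otimes v)=\sqrt{a_p}\,(h\cdot y(x))^{p-1}\,\eta_{x|A}\cdot v.
\label{eta}
\end{equation}
For $x\in Q_+$, the choice $h=y(x)$ shows that $\eta_{x|A}$ does not depend on $\kappa$ and is static over $A+x$.

Let $x\in Q_+$ and $x'\not\sim x$. We can choose $h\in H_1$ such that $t=h\cdot y(x)$ and $s=h\cdot y(x')$ satisfy $t\neq0$ and $t\neq s$, and also $t\neq-s$ if $\xi$ is odd. Then there is a linear combination $\psi$ of the functions $r^{p-1}$, $p\in\PP$, with $\psi(s)=0$ and $\psi(t)\neq0$. Indeed, there are $p<p'$ in $\PP$ with $t^{p'-p}\neq s^{p'-p}$, and we take $\psi(r)=r^{p'-1}-s^{p'-p}r^{p-1}$. By (\ref{order}) and (\ref{eta}),
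$$
\psi(t)(\eta_{x|A}-\eta_{x|A+x'})=\psi(s)(\eta_{x'|A}-\eta_{x'|A+x})=0.
$$
Therefore,
\begin{equation}
\eta_{x|A}\perp H_{A+x'}\quad\mbox{ whenever } x\in Q_+\mbox{ and } x'\not\sim x.
\label{chaos}
\end{equation}
We will also use the following fact about a static subspace $V$ over $A$:
\begin{equation}
\eta_{x|A}\perp V\mbox{ for } x\in Q_+\quad\Longrightarrow\quad V\mbox{ is frozen on } Q_+.
\label{freeze}
\end{equation}
To see this, apply Lemma \ref{Lrep} on $Q_+$ with $2\Theta=\Theta_{H_1}+P_1^{\otimes(q-1)}\otimes P_V$, where the last operator acts on the $q$th component only. The hypothesis holds by (\ref{eta}). For the resulting $\kappa$, almost surely $y(z)=y(x)\neq0$, and then $P_Vz=P_Vx$.

{\it Step 2. The class $Q_0$.} Let $U$ be the span of $Q_0$, so that $U\perp H_1$. We claim that
\begin{equation}
U\perp H_{x'}\quad\mbox{ for } x'\in Q_+.
\label{zero}
\end{equation}
By (\ref{chaos}) and (\ref{freeze}), $U$ is frozen on $Q_+$ over every $A$. By Lemma \ref{Lrep} with $\Theta=0$, $\delta_{x|A}\in\K(U)$ for $x\in Q_0$. Projecting (\ref{order}) onto $\K(U)$, we get $\delta_{x|A}=\delta_{x|A+x'}$ for $x\in Q_0$ and $x'\in Q_+$. By induction, for $x\in Q_0$ we have $\delta_{x|1}\perp\K(H_A)$ whenever all the replicas in $A\setminus\{1\}$ belong to $Q_+$.

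Let $W$ be the span of the spaces $H_{x'}$, $x'\in Q_+$. It is static over $\{1\}$ and is spanned by the $H_j$ with $j\geq2$ and $\sigma^j\in Q_+$. So $W$ is frozen on $Q_0$ over $\{1\}$. Since $\delta_{x|1}\in\K(U)$ there, the closure of $P_UW$ is frozen on $Q_0$ as well. As a subspace of $U$, it is also frozen on $Q_+$. It is therefore contained in $H_1\cap U=\{0\}$, which proves (\ref{zero}).

{\it Step 3. The other classes.} Write $\eta_x=\eta_{x|1}$. For an equivalence class $F\subseteq Q_+$ let $V_F$ be the span of $\eta_x$, $x\in F$, with $V_F=\{0\}$ if $G(F)=0$. Both $x'$ and $\eta_{x'}$ belong to $H_{1+x'}$, so (\ref{chaos}) gives $\eta_x\perp x'$ and $\eta_x\perp\eta_{x'}$ for inequivalent $x,x'\in Q_+$. For almost every $x$ with $\eta_x\neq0$, the set of $x'$ with $\eta_x\cdot\eta_{x'}>0$ has positive mass, so the class of $x$ has positive mass. Thus the span $\mathcal V$ of all $\eta_x$, $x\in Q_+$, is the orthogonal sum of the spaces $V_F$.

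The orthogonal complement of $\mathcal V+U$ is frozen on $Q_+$ by (\ref{freeze}), and on $Q_0$ because $\delta_{x|1}\in\K(U)$ there. So it lies in $H_1$. Now let $x\in Q_+$ have class $F(x)$. The vector $x-y(x)$ is orthogonal to $H_1$, to $U$ by (\ref{zero}), and to $V_F$ for $F\neq F(x)$. Since $U\perp\mathcal V$, we conclude that
\begin{equation}
x-y(x)\in V_{F(x)}\quad\mbox{ for } x\in Q_+.
\label{dec}
\end{equation}

{\it Step 4. The projections lie in $\Sigma$.} Let $y\neq0$ belong to the support of the law of $y(x)$ under $G$. If $y$ is not isolated in this support, we can choose pairwise inequivalent points $x_j$ in the support of $G$ that satisfy (\ref{dec}) and $y(x_j)\to y$. The vectors $x_j-y(x_j)$ are bounded and orthogonal, so $x_j\to y$ weakly and $y\in\Sigma$.

Suppose that $y$ is isolated. Then $F^+=\{x:y(x)=y\}$ has positive mass; let $F$ be the class containing it. Let $\Gamma$ be the element of smallest Hilbert-Schmidt norm in the convex hull of $(x-y(x))^{\otimes2}$, $x\in F$. As a function of a point $x$ of the class, $\Gamma$ is static over $1+x$. By (\ref{dec}) and Lemma \ref{LH}(ii), every $v$ in its range lies in $V_F\cap H_{1+x}$ for almost all $x\in F$.

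Take the scalar product of (\ref{order}), for $A=\{1\}$ and $x,x'\in F$, with $y^{\otimes(q-1)}\otimes v$. The terms $\delta_{x|1+x'}$ and $\delta_{x'|1+x}$ give zero. Since $q-1$ is even, (\ref{eta}) shows that $\eta_x\cdot v$ equals a constant $\lambda$ on $F$. For $x\in F^+$, the measure $\kappa$ of Step 1 is carried by the weak closure of the support of $G|_{F^+}$, because $y$ is isolated. Hence
$$
v\cdot x-\mathop{\rm ess\,sup}_{z\in F^+}v\cdot z\ \leq\ \lambda\ \leq\ v\cdot x-\mathop{\rm ess\,inf}_{z\in F^+}v\cdot z
$$
for almost all $x\in F^+$, which forces $\lambda=0$. So $v\perp V_F$, and therefore $v=0$. This proves that $\Gamma=0$.

It follows that, for any finite family of vectors $v_i$, the essential infimum over $F$ of $\sum_i(v_i\cdot(x-y(x)))^2$ is zero. Thus $y\in\Sigma$, or else $\xi$ is odd and $-y\in\Sigma$. When $\xi$ is odd, Lemma \ref{Lcone} gives $z\cdot x\geq0$ for all $z\in\Sigma$ and all $x$ in the support of $G$. Taking $x\in F^+$, we see that $-y\notin\Sigma$. So $y\in\Sigma$ in every case, which is the first claim of the lemma.

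The same positivity, with $z=y(x')$, now excludes $y(x)=-y(x')\neq0$ when $\xi$ is odd. So, almost surely, $P_1\sigma^2\neq P_1\sigma^3$ means that $\sigma^2\not\sim\sigma^3$. In this case $\sigma^3-P_1\sigma^3\perp H_2$, by (\ref{dec}) and (\ref{chaos}) if $\sigma^3\in Q_+$, and by (\ref{zero}) if $\sigma^3\in Q_0$.
\qed

In the next two lemmas, $a=P_1\sigma^2$ and $b=P_2\sigma^1$. Commuting projections play a similar role in the model theory of Hilbert spaces \cite{CH}.

\begin{lemma}\label{Lcomm}
Almost surely, $P_1P_2=P_2P_1$.
\end{lemma}
\pf By (\ref{orth}), almost every $x$ satisfies both conditions
$$
\bigl(P_1x=a\ \mbox{ or }\ P_2x=P_2P_1x\bigr),\qquad\bigl(P_2x=b\ \mbox{ or }\ P_1x=P_1P_2x\bigr).
$$
They are weakly closed and hold at $0$, so by Lemma \ref{Lorth} they hold at $a$ and $b$. The second condition at $x=a$ says that $P_2a=b$ or $a=P_1P_2a$, and in the latter case $P_2a=a$ by comparing norms. Thus $P_2a\in\{a,b\}$ and, similarly, $P_1b\in\{a,b\}$.

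Let $C=P_1P_2-P_2P_1$ and $x\in\Sigma$. If $P_1x=a$ or $P_2x=b$, then both $P_1P_2x$ and $P_2P_1x$ lie in $\{a,b\}$. Otherwise $P_2x=P_2P_1x$ and $P_1x=P_1P_2x$; comparing norms gives $P_1x=P_2x$, so $Cx=0$. In all cases $Cx$ is a multiple of $a-b$. Since $\Sigma$ spans $H$, the antisymmetric operator $C$ has rank at most one, and so it is zero.
\qed

\begin{lemma}\label{Lsym}
Almost surely, $P_1\sigma^2=P_2\sigma^1$.
\end{lemma}
\pf By Lemma \ref{Lcomm}, $h=a-b$ lies in $H_1\cap H_2$. Let us first show that
\begin{equation}
h\in H_3\quad\mbox{ or }\quad h\perp H_3.
\label{dich}
\end{equation}
If $P_3\sigma^1\neq P_3\sigma^2$, then (\ref{orth}) and Lemma \ref{Lcomm} give $a=P_1P_3\sigma^2=P_3a$, and likewise $b=P_3b$. If $P_3\sigma^1=P_3\sigma^2$, then $P_3a=P_1P_3\sigma^2=P_1P_3\sigma^1=P_3\sigma^1$, and likewise $P_3b=P_3\sigma^2$, so $P_3h=0$.

Suppose that $h\neq0$ and put $f(x)=h\cdot x$. Then $f(\sigma^2)-f(\sigma^1)=h\cdot(a-b)\neq0$. Let $\varphi_p=h^{\otimes p}/\sqrt{a_p}$ and $\lambda_p=\ell_1\cdot\varphi_p$, so that $\varphi_p\cdot k(x)=f(x)^p$. By Lemma \ref{LH}, $\ell_x\cdot\varphi_p=\ell_{1+x}\cdot\varphi_p=\lambda_p$ if $h\in H_x$, while $\ell_x\cdot\varphi_p=0$ if $h\perp H_x$.

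If $\lambda_q=0$, then (\ref{dich}) and Lemma \ref{Lcone} show that $f^q$ is constant on the support of $G$, which is false. Changing the sign of $h$ if necessary, we assume that $\lambda_q>0$. Take $p\in\PP$ with $p\neq q$, and let $\alpha=\lambda_p/\lambda_q$. By the same argument, $f^p-\alpha f^q$ is constant on the support. So $f$ takes finitely many values there, each with positive mass, and it takes the same values on $\Sigma$.

By Lemma \ref{Lrep} with $A=\emptyset$ and $\Theta=0$,
$$
0<\lambda_q=f(x)^q-\int f^q\,d\kappa
$$
for almost all $x$ with $h\in H_x$, and also for $x=\sigma^1,\sigma^2$. At such points $f$ is larger than its minimum on $\Sigma$. By (\ref{dich}), the minimum is attained at points with $h\perp H_x$. Since $x\in H_x$, the minimum is $0$. Consequently, $f^p-\alpha f^q=0$ on the support, and $f(\sigma^1)$, $f(\sigma^2)$ are positive solutions of $r^{p-q}=\alpha$. They must be equal, which is a contradiction.
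\qed

\noindent\textbf{Proof of Theorem \ref{Th2}(a).} By Lemma \ref{Lsym},
$$
R_{1,2}=\sigma^2\cdot P_2\sigma^1=\sigma^2\cdot P_1\sigma^2=|P_1\sigma^2|^2\geq0,
$$
and the same holds for every pair of replicas. Suppose that $R_{1,2}<\min(R_{1,3},R_{2,3})$. Then $P_1\sigma^2\neq P_1\sigma^3$ and $P_2\sigma^1\neq P_2\sigma^3$. By (\ref{orth}), $P_2\sigma^3=P_2P_1\sigma^3$ and $P_1\sigma^3=P_1P_2\sigma^3$, so $P_1\sigma^3=P_2\sigma^3$. This vector $v$ lies in $H_1$, and $|v|^2=v\cdot\sigma^2=R_{2,3}$. Therefore
$$
R_{2,3}=v\cdot P_1\sigma^2\leq\sqrt{R_{2,3}R_{1,2}},
$$
which contradicts $R_{1,2}<R_{2,3}$.
\qed

\noindent\textbf{Proof of Theorem \ref{Th2}(b).} Let $\Pi(m)$ denote the Poisson process on $(0,\infty)$ with intensity $u^{-1-m}du$. We use the following standard fact \cite{BS}: if $(u_i)$ is $\Pi(m)$ and $(g_i)$ are independent standard Gaussian marks, then, as point processes,
\begin{equation}
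\bigl(u_ie^{tg_i-mt^2/2},\,g_i-mt\bigr)_i\stackrel d=(u_i,g_i)_i.
\label{BS}
\end{equation}
Put $m=1/10$, $(\gamma_1,m_1)=(1/4,38/75)$ and $(\gamma_2,m_2)=(1/2,3/5)$. For $j=1,2$,
\begin{equation}
m\gamma_j+m_j(1-\gamma_j^2)=\frac12,\qquad\frac m{\gamma_j}<m_j<1.
\label{par}
\end{equation}
Let $(u_i)$ be $\Pi(m)$ and let $(v_{ijn})_n$ be $\Pi(m_j)$, all independent. Let $c_j=\gamma_j^{1/p}$, and let $e_i,e_{ijn}$ be orthonormal vectors. Define $G$ by giving the point
$$
x_{ijn}=c_je_i+(1-c_j^2)^{1/2}e_{ijn}
$$
a weight proportional to $u_i^{\gamma_j}v_{ijn}$. The total weight is finite, because $(u_i^{\gamma_j})$ is a multiple of $\Pi(m/\gamma_j)$ and $\sum_nv_{ijn}$ has a finite moment of order $m/\gamma_j<m_j$.

On these points, the field with covariance $(x\cdot x')^p$ is $\gamma_jg_i+(1-\gamma_j^2)^{1/2}g_{ijn}$ with independent standard Gaussians. Apply (\ref{BS}) to each Poisson process. By (\ref{par}), the change of density is equivalent in law to multiplying all the weights by one constant and adding $t/2$ to all the values of the field. This is (\ref{U}) with $c=1/2$. However, $x_{i11}\cdot x_{i12}=c_1^2$, while both points have the larger overlap $c_1c_2$ with $x_{i21}$.
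\qed

\noindent\textbf{Proof of Corollary \ref{Cor}.} The limits are $\xi$-stable by the argument of Section 1.2 in \cite{ACh}, which we recall. In law, the change of density (\ref{tilt}) replaces $\beta$ by $\beta_N=(\beta^2+t^2/N)^{1/2}$. For a function $|f|\leq1$ of $n$ replicas, $|\partial_\beta\e\la f\ra|\leq n(NF_N'')^{1/2}$. So $\e\la f\ra$ changes by at most
$$
n\bigl(N(\beta_N-\beta)\bigr)^{1/2}\bigl(F_N'(\beta_N)-F_N'(\beta)\bigr)^{1/2},
$$
which tends to zero by convexity and differentiability. The map (\ref{tilt}) is continuous for the weak convergence of the laws of the overlaps of distinct replicas (Theorem 1.4 in \cite{ACh}). Hence every limit is $\xi$-stable, and Theorem \ref{Th2} applies.

In the Ising model, keep in $H_N$ finitely many terms, at least two, whose degrees have greatest common divisor $d$. Put the other terms and the external field into $\mu_N$. The limiting free energy exists \cite{PParisi} and has a partial derivative in each coefficient $\sqrt{a_p}$ (\cite{PDiff}, \cite{Pbook}). Being convex, it is jointly differentiable in any finite set of them.
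\qed

\section{Proof of Theorem \ref{Th3}.}

Recall from Chapter 2 of \cite{Pbook} that, for every probability measure $\zeta$ on $[0,1]$, the RPC with overlap law $\zeta$ has the only overlap array for which the conditional law of $R_{1,n+1}$, given the overlaps of the first $n$ replicas, is
\begin{equation}
\frac1n\Bigl(\zeta+\sum_{l=2}^n\delta_{R_{1,l}}\Bigr)
\label{full}
\end{equation}
for all $n$. By Theorem \ref{Th1}, mixtures of RPC are $r^p$-stable for every $p$.

Suppose that $\sum_{p\in\PP}1/p=\infty$ and $G$ is $r^p$-stable for all $p\in\PP$. Let $c_p(G)$ be the variable of Lemma \ref{Lspeed} for the power $p$. If a law satisfies (\ref{GG}) with a constant $c$, then comparison with (\ref{GGc}) shows that $c(G)=c$, because $c(G)$ is a function of the overlap array. So Lemma \ref{Linh}, applied conditionally on $c_p(G)$, shows that $c_p$ is not affected by the change of density for any other power. The whole sequence $(c_p)_{p\in\PP}$ is thus static for each power. By (\ref{GGc}), given this sequence, (\ref{GG}) holds for all $p\in\PP$ simultaneously. The overlaps are nonnegative by Theorem \ref{Th1}(b) for an odd power. By the M\"untz theorem, $1$ and $r^p$, $p\in\PP$, span a dense subspace of $C[0,1]$. So the conditional laws satisfy (\ref{full}), and $G$ is a mixture of RPC.

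Now suppose that $\sum_{p\in\PP}1/p<\infty$. Then the span of the same functions is not dense in $C[1/2,1]$ (see Section 4.2 in \cite{BE}). The Jordan decomposition of an annihilating measure gives probability measures $\vartheta_1,\vartheta_2$, carried by disjoint sets $E_1,E_2\subseteq[1/2,1]$, with equal $p$th moments for all $p\in\PP$. Let $\zeta_j=(\delta_0+\vartheta_j)/2$.

The RPC with overlap law $\zeta_j$ can be written as $\sum_iw_iG_{j,i}$. Here $(w_i)$ has the Poisson-Dirichlet distribution $PD(1/2)$, and the clusters $G_{j,i}$ are i.i.d. up to isometry, are independent of $(w_i)$, lie in orthogonal subspaces, and have overlaps in $E_j$. (For finite cascades this decomposition is the standard branching property \cite{BS}, \cite{Pbook}. It passes to the limit because the nonzero overlaps stay above $1/2$.) Let $J(i)\in\{1,2\}$ be independent fair labels, and let
$$
G=\sum_iw_iG_{J(i),i},
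$$
with independent clusters in orthogonal subspaces. Given the overlaps of $n$ replicas and the label $j$ of the cluster of $\sigma^1$, the law of $R_{1,n+1}$ is the same as in the $j$th RPC, since the other clusters affect it only through their weights. It is therefore (\ref{full}) with $\zeta=\zeta_j$. The $p$th moments of $\zeta_1$ and $\zeta_2$ agree for $p\in\PP$, so $G$ satisfies (\ref{GG}) for each of these powers, and it is $r^p$-stable by Theorem \ref{Th1}.

For this $G$, the event $\{R_{1,2}\in E_1,R_{1,3}\in E_2\}$ is null, while $\{R_{1,2}\in E_1,R_{3,4}\in E_2\}$ has positive probability. For an RPC the first event has probability $\zeta(E_1)\zeta(E_2)/2$, and when this is zero the second event is null too. So $G$ is not a mixture of RPC.
\qed

\end{document}
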